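\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\bC{{\mathbb C}}
\def\bR{{\mathbb R}}
\def\cA{{\mathcal A}}
\def\cT{{\mathcal T}}
\def\ev{{\mathrm{ev}}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\dist{\operatorname{dist}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}

\begin{document}
\title{Polynomial inscriptions and Fourier series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Greene and Lobb that any six concyclic points are carried into any smooth Jordan curve by a non-constant polynomial of degree at most two.
The same proof applies to $2(d+1)$ concyclic points and degree at most $d$, for every $d \ge 1$, which settles a conjecture of theirs.
In place of the theorem of Fukaya and Irie, it uses Fourier series, the Riemann mapping theorem, and the mod~2 degree in finite dimensions.
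\end{abstract}

\maketitle

\section{Introduction.}

The Square Peg Problem of Toeplitz asks whether every Jordan curve passes through the vertices of a square.
Using symplectic geometry, Greene and Lobb showed that a smooth Jordan curve passes through the vertices of a similar copy of any rectangle \cite{GL1}, and then of any cyclic quadrilateral \cite{GL2}.
An orientation-preserving similarity of $\bC$ is a polynomial of degree one, and in \cite{GL3} they asked what happens in higher degree.

\subsection*{Polynomials.}
Following \cite{GL3}, a \emph{degree-$d$ inscription} of a finite set $Q \subset \bC$ into a Jordan curve $\gamma \subset \bC$ is a non-constant polynomial $p \in \bC[z]$ of degree at most $d$ with $p(Q) \subset \gamma$.
The main result of that paper is the following.

\begin{thm}[{\cite[Theorem 1.2]{GL3}}]
\label{thm:six}
Any six concyclic points admit a degree-$2$ inscription into any smooth Jordan curve.
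\end{thm}

The proof in \cite{GL3} performs Lagrangian surgery on two tori in $\bC^3$ along a circle of clean intersection and identifies the result as an immersed $S^1 \times \Sigma_2$.
It then invokes the theorem of Fukaya and Irie on aspherical Lagrangians \cite{fukaya,irie}, which rests on virtual fundamental chains and chain-level string topology.

We give a direct proof that needs no surgery, Floer homology, or Gromov compactness theorem, and uses only the standard complex structure.
The value of $d$ plays no role in it, so we obtain Theorem \ref{thm:six} as the case $d=2$ of the following statement, which is \cite[Conjecture 1.1]{GL3}.

\begin{thm}
\label{thm:main}
For every $d \ge 1$, any $2(d+1)$ concyclic points admit a degree-$d$ inscription into any smooth Jordan curve.
\end{thm}

\noindent
Theorem \ref{thm:main} also contains the cyclic quadrilateral theorem \cite{GL2} and the pinwheel theorem \cite[Theorem 1.5]{GL3}. We use neither.

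\subsection*{Linking.}
As in \cite{GL3}, inscriptions correspond to intersections of two Lagrangians, which also meet in a circle of constant polynomials.
Suppose that they meet nowhere else.
Rather than surger the circle, we push the Lagrangians apart.
We can do so in two ways, and the resulting linking numbers differ by one.
The next result says that both are even.

Recall that a real $N$-dimensional subspace $\Lambda \subset \bC^N$ is \emph{Lagrangian} if $\Im \sum_k z_k \ol{z'_k} = 0$ for all $z,z' \in \Lambda$.

\begin{thm}
\label{thm:parity}
Let $\Gamma_1,\dots,\Gamma_N \subset \bC$, $N \ge 2$, be smooth Jordan curves enclosing areas $A_1,\dots,A_N$, with $A_1 \le A_k$ for all $k$.
Let $\Omega$ be the open region bounded by $\Gamma_1$, let $b_2 \in \Gamma_2$, and set
\[
L = \Gamma_1 \times \dots \times \Gamma_N, \qquad S = \Omega \times \{b_2\} \times \Gamma_3 \times \dots \times \Gamma_N.
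\]
If a Lagrangian subspace $\Lambda \subset \bC^N$ is disjoint from $L$ and transverse to $S$, then $\Lambda \cap S$ consists of an even number of points.
\end{thm}

\noindent
The hypothesis on areas is needed: take $\Lambda = \{(z,\ol z)\} \subset \bC^2$ and two circles centered at $0$, with $\Gamma_1$ the larger.

The method is as follows.
Points of $\Lambda \cap S$ correspond to holomorphic disks with boundary on $L$, area $A_1$, and center on $\Lambda$.
The boundary of such a disk has no negative Fourier coefficients.
We deform this condition, in finitely many coefficients, into one which forces the loop to come close to $\Lambda$ and which therefore has no solutions.
Because $A_1$ is the least of the areas, no solutions escape during the deformation.
So they cancel in pairs.

\subsection*{Earlier work.}
The symplectic recasting of the problem comes from \cite{GL3}.
Lemma \ref{lem:weights} and statement \eqref{eq:kernel} below are versions of its Propositions 2.3 and 2.5, with shorter proofs.

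The closest relatives of Theorem \ref{thm:parity} are the unlinking theorems of Dimitroglou Rizell and Evans for monotone Lagrangian tori \cite{DRE} and of C\^ot\'e for certain non-monotone tori in $\bC^2$ \cite{cote}.
They too use disks of least area, and they are proved by neck-stretching.
Deforming holomorphic curves whose area is too small to permit bubbling is Gromov's idea \cite{gromov}.
Our deformation is a finite-rank substitute for varying the modulus of a holomorphic annulus, as Tonkonog and Vianna do in \cite{TV}.
Splitting the action of a loop by Fourier modes is familiar from \cite{HZ}.
Lemma \ref{lem:RH} is the classical solution of the linear Riemann--Hilbert problem (see \cite{wegert}), and Lemma \ref{lem:half}(b) is essentially the observation of Boutet de Monvel and Gabber that $H^{1/2}$ loops have a degree \cite[Appendix]{BGP}, \cite{BN}.
We include proofs of both lemmas.
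In a similar spirit to this paper, Sukhov and Tumanov proved the non-squeezing theorem by classical analysis \cite{ST}.

\subsection*{Plan of the paper.}
Section \ref{sec:poly} deduces Theorem \ref{thm:main} from Theorem \ref{thm:parity}, and Section \ref{sec:loops} proves Theorem \ref{thm:parity}.

\subsection*{Conventions.}
Smooth means $C^\infty$, and Jordan curves are oriented counterclockwise.
Besides Sard's theorem, the implicit function theorem, and other textbook facts, we use the following.
\begin{itemize}
\item[(R)] The region bounded by a smooth Jordan curve is the image of the unit disk under a conformal map, and any such map extends to a diffeomorphism of the closures \cite[Chapter 3]{pommerenke}.
\item[(D)] Let $Y$ be a smooth $m$-manifold without boundary.
If $Y$ maps smoothly and properly to an open ball in $\bR^m$, then the number of preimages of a regular value has constant parity.
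If $F \colon [0,1] \times Y \to \bR^m$ is smooth with compact zero set, and $0$ is a regular value of $F_0$ and $F_1$, then the numbers of zeros of $F_0$ and $F_1$ have the same parity (see \cite[\S 4]{milnor}).
\end{itemize}
We write $\cT_m$ for the space of real trigonometric polynomials of degree at most $m$ on the unit circle $S^1 = \{w = e^{it}\}$.
It has dimension $2m+1$.
A nonzero $f \in \cT_m$ has at most $2m$ zeros, since $w^m f$ is a polynomial of degree at most $2m$.

\section{Polynomials and parity.}
\label{sec:poly}

In this section we realize the polynomials of degree at most $d$ as a Lagrangian subspace, and we apply Theorem \ref{thm:parity} to two tori built from parallel copies of $\gamma$.

Set $N = 2(d+1) \ge 4$.
After precomposing with a polynomial of degree one, we may assume that the given points $q_1,\dots,q_N$ lie on $S^1$, in cyclic order.
Let $P$ be the space of complex polynomials of degree at most $d$.
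It has real dimension $N$.

\subsection{A Lagrangian subspace.}

\begin{lem}
\label{lem:weights}
There are nonzero real numbers $c_1,\dots,c_N$ of alternating signs such that $\sum_k c_k f(q_k) = 0$ for all $f \in \cT_d$.
\end{lem}

\begin{proof}
Since $\dim \cT_d = N-1$, there is a nontrivial relation of this form.
Given $k<N$, some nonzero $f \in \cT_d$ vanishes at the $2d$ points $q_j$ with $j \ne k,k+1$.
It has no further zeros, so $f(q_k)$ and $f(q_{k+1})$ are nonzero and have the same sign.
Hence $c_{k+1} = -c_k f(q_k)/f(q_{k+1})$ is a negative multiple of $c_k$.
\end{proof}

Relabel the points cyclically and rescale so that $c_1 = 1 \le |c_k|$ for all $k$.
Then $c_3 > 0 > c_4$.
Define similarities $\iota_k$ of $\bC$ by $\iota_k(z) = |c_k|^{1/2} z$ if $c_k>0$ and $\iota_k(z) = |c_k|^{1/2}\, \ol z$ if $c_k<0$.
Then $\iota_k$ multiplies areas by $|c_k|$.
The real-linear map
\[
\ev \colon P \longrightarrow \bC^N \colon p \longmapsto \big(\iota_1(p(q_1)),\dots,\iota_N(p(q_N))\big)
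\]
is injective.
Its image $\Lambda$ is Lagrangian: for $p,r \in P$ the function $\Im(p \ol r)$ on $S^1$ belongs to $\cT_d$, so
\[
\Im \sum_k \ev(p)_k \, \ol{\ev(r)_k} = \sum_k c_k \Im \big( p(q_k) \ol{r(q_k)} \big) = 0.
\]

\subsection{Two push-offs.}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:parity}]
Choose a smooth proper function $\rho \colon \bC \to \bR$ which is negative inside $\gamma$, positive outside, and equal to the signed distance near $\gamma$.
For small $\eta \ge 0$, the level set $\rho^{-1}(\eta)$ is a smooth Jordan curve enclosing at least as much area as $\gamma$.
Define
\[
G = (G_1,\dots,G_N) \colon P \longrightarrow \bR^N, \qquad G_k(p) = \rho(p(q_k)).
\]
A polynomial in $P$ is a linear function of its values at any $d+1$ points, so $G$ is proper.
In particular, $G(P)$ is closed.
Suppose that there is no inscription.
Then $G^{-1}(0)$ is the circle $\Delta$ of constant polynomials with value in $\gamma$.

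At a point $a \in \Delta$ we have $dG_k(h) = f(q_k)$, where $f = \Re(\ol\zeta h) \in \cT_d$ and $\zeta$ is the outward unit normal to $\gamma$ at $a$.
If $f$ vanishes at $N-1$ points, then it vanishes identically, and so $h$ is a constant tangent to $\gamma$ at $a$.
Therefore, at every point of $\Delta$,
\begin{gather}
\textstyle\sum_k c_k \, dG_k = 0, \label{eq:relation} \\
\text{any $N-1$ of the $dG_k$ have common kernel } T\Delta. \label{eq:kernel}
\end{gather}

\emph{Step 1: for each standard basis vector $e_j \in \bR^N$ and all small $\epsilon>0$, we have $\epsilon e_j \notin G(P)$.}
By \eqref{eq:kernel} and the implicit function theorem, $\Delta$ has a neighborhood in which the $N-1$ equations $G_k = 0$, $k \ne j$, cut out exactly $\Delta$.
By properness, $G^{-1}(\epsilon e_j)$ lies in this neighborhood when $\epsilon$ is small.
It is therefore contained in $\Delta$, and so it is empty.

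\emph{Step 2: an even count.}
Consider the proper map
\[
\Phi \colon P \longrightarrow \bC \times \bR^{N-2} \colon p \longmapsto \big(p(q_2), G_3(p), \dots, G_N(p)\big).
\]
Given $y = (b,\eta_3,\dots,\eta_N)$, put $\eta_2 = \rho(b)$.
Call $y$ \emph{good} if it is a regular value of $\Phi$, the numbers $\eta_2,\dots,\eta_N$ are small and positive, and $(0,\eta_2,\dots,\eta_N) \notin G(P)$.
For good $y$, take
\[
\Gamma_1 = \gamma, \qquad \Gamma_k = \iota_k(\rho^{-1}(\eta_k)) \quad (k \ge 2), \qquad b_2 = \iota_2(b).
\]
Then $\Gamma_1$ encloses the least area, and $\Lambda$ is disjoint from $L$.
Moreover, $\ev(p) \in S$ exactly when $\Phi(p) = y$ and $G_1(p)<0$, and these intersections are transverse because $y$ is a regular value.
By Theorem \ref{thm:parity},
\[
n(y) := \# \{ p \in \Phi^{-1}(y) : G_1(p) < 0 \} \quad \text{is even for all good } y.
\]

\emph{Step 3: a change of parity.}
Fix $a \in \Delta$ and let $y_0 = \Phi(a) = (a,0,\dots,0)$.
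By \eqref{eq:kernel}, $\Phi$ is a local diffeomorphism at $a$.
Also, $a$ is the only point of $\Phi^{-1}(y_0)$ at which $G_1$ vanishes.
Since $\Phi$ is proper, a small enough open ball $O$ about $y_0$ has two properties: the component $B$ of $\Phi^{-1}(O)$ containing $a$ maps diffeomorphically onto $O$, and $G_1$ has no zeros on the other components.
The union of those other components on which $G_1<0$ maps properly to $O$.
By (D), its contribution to $n(y)$ has the same parity for all regular values $y \in O$.

It remains to examine the contribution of $B$.
For $j \in \{3,4\}$, let $y_j(\epsilon)$ be obtained from $y_0$ by setting $\eta_j = \epsilon$, and let $p_j(\epsilon)$ be its preimage in $B$.
Along this path $G_j = \epsilon$ and $G_k = 0$ for $k \ne 1,j$, so \eqref{eq:relation} gives
\[
G_1(p_j(\epsilon)) = -c_j \epsilon + O(\epsilon^2).
\]
Fix a small $\epsilon>0$.
Then $G_1(p_3(\epsilon)) < 0 < G_1(p_4(\epsilon))$.
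By Step 1, the closedness of $G(P)$, and Sard's theorem, there are good values arbitrarily close to each $y_j(\epsilon)$.
The component $B$ contributes $1$ to $n(y)$ near $y_3(\epsilon)$ and $0$ near $y_4(\epsilon)$.
Thus $n(y)$ takes both parities on good values, which contradicts Step 2.
\end{proof}

\section{Loops on a torus.}
\label{sec:loops}

We now prove Theorem \ref{thm:parity}, whose notation and hypotheses are in force throughout this section.
Section \ref{sec:deform} defines the deformation and reduces the theorem to two propositions.
Sections \ref{sec:disks} and \ref{sec:compact} prove them.

\subsection{The deformation.}
\label{sec:deform}
For a function $u = \sum_m \wh u(m) w^m$ on $S^1$ with values in $\bC$ or $\bC^N$, let $H^r$ denote the Sobolev space with $\|u\|_{H^r}^2 = \sum_m (1+|m|)^{2r} |\wh u(m)|^2$.
Scalar functions in $H^1$ are continuous and form a Banach algebra, and composition with a smooth function is a smooth operation on $H^1$.
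The \emph{action}
\[
\cA(u) = \pi \sum_m m \, |\wh u(m)|^2
\]
is continuous on $H^{1/2}$.
For an $H^1$ loop in $\bC$ it equals the signed area $\frac12 \int \Im(\ol u \dot u) \, dt$.
Hence an $H^1$ loop of degree $n$ in $\Gamma_k$ has action $nA_k$.

Since $\Lambda$ is Lagrangian, its real orthogonal complement is $i\Lambda$.
So the reflection $\sigma$ in $\Lambda$ is a conjugate-linear isometry of $\bC^N$.
Let $\delta = \dist(L,\Lambda) > 0$, and fix an integer $M > A_1/(\pi \delta^2)$.
For $s \in [0,1]$, consider the linear conditions
\begin{equation}
\label{eq:Es}
\wh u(0) \in \Lambda, \qquad \wh u(-m) = s\, \sigma \wh u(m) \ \ (1 \le m \le M), \qquad \wh u(-m) = 0 \ \ (m > M).
\tag{$E_s$}
\end{equation}

\begin{lem}
\label{lem:action}
If $u \in H^{1/2}$ satisfies \eqref{eq:Es} and takes values in $L$ almost everywhere, then $\cA(u) > 0$.
If $s=1$, then $\cA(u) > A_1$.
\end{lem}

\begin{proof}
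We have
\[
\cA(u) = \pi (1-s^2) \sum_{m=1}^M m |\wh u(m)|^2 + \pi \sum_{m>M} m |\wh u(m)|^2 .
\]
If $s<1$, then this is positive unless $u$ is the constant $\wh u(0) \in \Lambda$, which is impossible as $L \cap \Lambda = \emptyset$.
If $s=1$, then $\sum_{|m| \le M} \wh u(m) w^m$ is fixed by $\sigma$, so it takes values in $\Lambda$.
It is therefore at distance at least $\delta$ from $u$ almost everywhere, and Parseval's identity gives $\sum_{m>M} |\wh u(m)|^2 \ge \delta^2$.
Hence $\cA(u) \ge \pi M \delta^2 > A_1$.
\end{proof}

Fix $b_1 \in \Gamma_1$, and put $\kappa_1 = 1$ and $\kappa_k = 0$ for $k \ge 2$.
Let $X$ be the Hilbert manifold of $H^1$ loops $u = (u_1,\dots,u_N) \colon S^1 \to L$ such that
\[
\deg u_k = \kappa_k \ \text{ for all } k, \qquad u_1(1) = b_1, \qquad u_2(1) = b_2.
\]
Every $u \in X$ has $\cA(u_k) = \kappa_k A_k$, and so $\cA(u) = A_1$.
Let
\[
Y = \{ u \in X : \wh u(m) = 0 \text{ for all } m < -M \},
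\]
and define $F \colon [0,1] \times Y \to i\Lambda \times (\bC^N)^M$ by
\[
F_s(u) = \Big( \wh u(0) - \sigma \wh u(0), \ \big( \wh u(-m) - s \, \sigma \wh u(m) \big)_{m=1}^M \Big).
\]
The zeros of $F_s$ are the loops in $X$ that satisfy \eqref{eq:Es}.
The target of $F$ has real dimension $N + 2NM$.

\begin{prop}
\label{prop:disks}
The space $Y$ is a smooth submanifold of $X$ of dimension $N+2NM$.
The zeros of $F_0$ are nondegenerate and are in bijection with $\Lambda \cap S$.
\end{prop}

\begin{prop}
\label{prop:compact}
The zero set of $F$ is compact.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:parity}]
The map $F$ is smooth, being the restriction of a family of bounded linear maps that is affine in $s$.
By Lemma \ref{lem:action}, $F_1$ has no zeros.
By the two propositions and (D), the number of points of $\Lambda \cap S$ is even.
\end{proof}

\subsection{Holomorphic disks.}
\label{sec:disks}
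Write $H^1 = H^1_+ \oplus H^1_-$, where $H^1_+$ is spanned by the modes $m \ge 0$ and $H^1_-$ by the modes $m<0$.
Let $\Pi$ be the projection to $H^1_-$.
Functions in $H^1_+$ extend continuously to holomorphic functions on the unit disk, and $\wh u(0)$ is the value at the center.
Let $H^1_\bR$ denote the real-valued functions in $H^1$.

\begin{lem}
\label{lem:RH}
Let $\tau \colon S^1 \to \bC \setminus \{0\}$ be an $H^1$ loop with winding number $\kappa \ge 0$.
Then $\Pi \colon \tau H^1_\bR \to H^1_-$ is surjective, with kernel $e^h w^\kappa \cT_\kappa$ for some $h \in H^1_+$.
\end{lem}

\begin{proof}
Write $\tau = w^\kappa e^\varphi$ with $\varphi \in H^1$.
Doubling the positive Fourier modes of $i\Im\varphi$ and discarding the negative ones gives $h \in H^1_+$ with $\Im h = \Im \varphi$.
Then $e^{\varphi-h}$ is real and positive, so $\tau H^1_\bR = e^h w^\kappa H^1_\bR$.
Comparing Fourier coefficients shows that
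\[
w^\kappa H^1_\bR + H^1_+ = H^1 \qquad \text{and} \qquad w^\kappa H^1_\bR \cap H^1_+ = w^\kappa \cT_\kappa.
\]
Now multiply by $e^h$, which is an automorphism of both $H^1$ and $H^1_+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:disks}]
Let $u \in X$, and let $\tau_k$ be the unit tangent to $\Gamma_k$ along $u_k$.
By the theorem of turning tangents, $\tau_k$ has winding number $\kappa_k$.
The tangent space $T_uX$ consists of the $v = (v_1,\dots,v_N)$ with $v_k \in \tau_k H^1_\bR$ and $v_1(1) = v_2(1) = 0$.
Apply Lemma \ref{lem:RH} in each coordinate.
The kernel there contains $e^h w^\kappa$, which is nonzero at $w=1$, so imposing $v_k(1)=0$ preserves surjectivity and lowers the dimension of the kernel by one.
Thus $\Pi \colon X \to H^1_-$ is a submersion whose fibers have dimension $3 + (N-1) - 2 = N$.
As $Y$ is the preimage of a subspace of dimension $2NM$, it is a submanifold of dimension $N+2NM$.

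Let $Y_0 = X \cap H^1_+$ be the fiber over $0$, and let $u \in Y_0$.
For $k \ge 2$, the argument principle shows that $u_k$ takes no value off $\Gamma_k$ in the disk, so it is constant.
Likewise, $u_1$ takes each value in $\Omega$ once and no value outside $\ol\Omega$.
Being an open map, it is a conformal map of the disk onto $\Omega$.
By (R), for each $z \in \Omega$ there is exactly one such map with $0 \mapsto z$ and $1 \mapsto b_1$, and its boundary values lie in $H^1$.
Hence $u \mapsto \wh u(0)$ is a smooth bijection $Y_0 \to S$.
It carries the zeros of $F_0$ onto $\Lambda \cap S$.

Finally, let $u$ be a zero of $F_0$ and let $v \in \ker d_uF_0$.
Then $\Pi v = 0$ and $\wh v(0) \in \Lambda$.
The first condition says that $v$ is tangent to $Y_0$, so $\wh v(0)$ is tangent to $S$.
Since $\Lambda$ and $S$ are transverse and of complementary dimensions, $\wh v(0) = 0$.
By Lemma \ref{lem:RH}, $v_k = e^{h_k} w^{\kappa_k} \xi_k$ with $\xi_k \in \cT_{\kappa_k}$, so $\wh v(0) = 0$ means that $\wh \xi_k(-\kappa_k) = 0$ for all $k$.
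For $k \ge 2$ this gives $\xi_k = 0$.
For $k=1$ it shows that $\xi_1$ is constant, and then $v_1(1)=0$ gives $\xi_1=0$.
Hence $v=0$.
\end{proof}

\subsection{Compactness.}
\label{sec:compact}
We first obtain convergence in $H^{1/2}$ and then improve it to $H^1$.
Each step needs a lemma about loops in a single smooth Jordan curve $\Gamma \subset \bC$.

\begin{lem}
\label{lem:half}
\textup{(a)} If $\phi \colon \bC \to \bC$ is Lipschitz, then $u \mapsto \phi \circ u$ is a continuous map $H^{1/2} \to H^{1/2}$.

\textup{(b)} If $u \in H^{1/2}$ takes values in $\Gamma$ almost everywhere, then $\cA(u)$ is an integer multiple of the area enclosed by $\Gamma$.
\end{lem}

\begin{proof}
Put $Du(w,w') = (u(w)-u(w'))/(w-w')$.
Parseval's identity gives
\[
\iint_{S^1 \times S^1} |Du|^2 \, dt \, dt' = 4\pi^2 \sum_m |m| \, |\wh u(m)|^2.
\]

(a) We have $|D(\phi \circ u)| \le \mathrm{Lip}(\phi) |Du|$.
Suppose that $u^\nu \to u$ in $H^{1/2}$.
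Then $\phi \circ u^\nu \to \phi \circ u$ in $L^2$.
Every subsequence has a further subsequence along which $u^\nu \to u$ almost everywhere and the $|Du^\nu|$ are bounded by one $L^2$ function.
Along it, $D(\phi \circ u^\nu) \to D(\phi \circ u)$ in $L^2$ by dominated convergence.

(b) Let $u_\ell(w)$ be the average of $u$ over the arc $I$ of length $\ell$ centered at $w$.
Then $u_\ell \in H^1$, and $u_\ell \to u$ in $H^{1/2}$ as $\ell \to 0$.
Furthermore,
\[
\dist(u_\ell(w),\Gamma)^2 \le \frac1{\ell^2} \iint_{I \times I} |u(e^{it})-u(e^{it'})|^2 \, dt \, dt' \le \iint_{I \times I} |Du|^2 \, dt \, dt',
\]
which tends to $0$ uniformly in $w$.
Choose a smooth, compactly supported $\phi \colon \bC \to \bC$ which retracts a neighborhood of $\Gamma$ onto $\Gamma$.
For small $\ell$, $\phi \circ u_\ell$ is an $H^1$ loop in $\Gamma$, so its action is an integer multiple of the enclosed area.
By (a), these actions converge to $\cA(\phi \circ u) = \cA(u)$.
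\end{proof}

\begin{lem}
\label{lem:hankel}
Let $u^\nu$ be $H^1$ loops in $\Gamma$ with $\wh{u^\nu}(m) = 0$ for $m < -M$.
If they converge in $H^{1/2}$, then a subsequence converges in $H^1$.
\end{lem}

\begin{proof}
Choose a smooth, compactly supported $\phi \colon \bC \to \bC$ equal on $\Gamma$ to the square of the unit tangent, and put $\beta^\nu = \phi \circ u^\nu$.
Since $\dot u^\nu$ is tangent to $\Gamma$, we have $\dot u^\nu = \beta^\nu \, \ol{\dot u^\nu}$.
In terms of the Fourier coefficients $x^\nu = (x^\nu_j)_{j \ge -M} \in \ell^2$ of $\dot u^\nu$, this gives
\[
x^\nu = K^\nu \ol{x^\nu}, \qquad \text{where} \quad K^\nu = \big( \wh{\beta^\nu}(j+k) \big)_{j,k \ge -M}.
\]
For any $\beta \in H^{1/2}$,
\[
\sum_{j,k \ge -M} |\wh\beta(j+k)|^2 = \sum_{m \ge -2M} (m+2M+1) |\wh \beta(m)|^2 \le (2M+1) \|\beta\|^2_{H^{1/2}}.
\]
The $\beta^\nu$ converge in $H^{1/2}$ by Lemma \ref{lem:half}(a).
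So the $K^\nu$ converge in Hilbert--Schmidt norm, and their limit is a compact operator.
Consequently, any bounded sequence $y^\nu \in \ell^2$ with $y^\nu = K^\nu \ol{y^\nu}$ has a convergent subsequence.

Each entry $x^\nu_j = ij \, \wh{u^\nu}(j)$ is bounded independently of $\nu$.
If $\|x^\nu\| \to \infty$ along a subsequence, then the unit vectors $x^\nu/\|x^\nu\|$ would subconverge to a unit vector with all entries zero.
Hence $x^\nu$ is bounded, and so it has a convergent subsequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compact}]
Let $(s^\nu,u^\nu)$ be a sequence of zeros of $F$.
For each $k$,
\begin{equation}
\label{eq:energy}
\pi \sum_{m>0} m |\wh{u^\nu_k}(m)|^2 = \kappa_k A_k + \pi \sum_{m=1}^M m |\wh{u^\nu_k}(-m)|^2.
\end{equation}
The right side is bounded because $L$ is, so the $u^\nu$ are bounded in $H^{1/2}$.
Pass to a subsequence along which $s^\nu \to s$ and $u^\nu \to u$ in $L^2$ and almost everywhere, with $u \in H^{1/2}$.
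Then $u$ satisfies \eqref{eq:Es} and takes values in $L$ almost everywhere.

By Lemma \ref{lem:half}(b), $\cA(u_k) = n_k A_k$ for integers $n_k$.
The finite sum on the right of \eqref{eq:energy} passes to the limit, so Fatou's lemma gives $n_k \le \kappa_k$.
If any of these inequalities were strict, say for the index $j$, we would have
\[
\cA(u) = \sum_k n_k A_k \le A_1 - A_j \le 0,
\]
contrary to Lemma \ref{lem:action}.
Hence $n_k = \kappa_k$ for all $k$, which says that \eqref{eq:energy} also holds for $u$.
So $\|u^\nu\|_{H^{1/2}} \to \|u\|_{H^{1/2}}$.
Together with convergence of the Fourier coefficients, this shows that $u^\nu \to u$ in $H^{1/2}$.

By Lemma \ref{lem:hankel}, applied in each coordinate, a subsequence converges to $u$ in $H^1$, and hence uniformly.
The conditions defining $Y$ pass to uniform limits, so $u \in Y$ and $F_s(u) = 0$.
\end{proof}

\begin{thebibliography}{99}

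\bibitem{BGP}
A. Boutet de Monvel-Berthier, V. Georgescu, and R. Purice, \emph{A boundary value problem related to the Ginzburg--Landau model}, Comm. Math. Phys. \textbf{142} (1991), 1--23.

\bibitem{BN}
H. Brezis and L. Nirenberg, \emph{Degree theory and BMO; Part I: Compact manifolds without boundaries}, Selecta Math. (N.S.) \textbf{1} (1995), 197--263.

\bibitem{cote}
L. C\^ot\'e, \emph{On linking of Lagrangian tori in $\bR^4$}, arXiv:1806.07853.

\bibitem{DRE}
G. Dimitroglou Rizell and J. D. Evans, \emph{Unlinking and unknottedness of monotone Lagrangian submanifolds}, arXiv:1211.6633.

\bibitem{fukaya}
K. Fukaya, \emph{Application of Floer homology of Lagrangian submanifolds to symplectic topology}, Morse theoretic methods in nonlinear analysis and in symplectic topology, Springer, 2006, pp.~231--276.

\bibitem{GL1}
J. E. Greene and A. Lobb, \emph{The rectangular peg problem}, Ann. of Math. (2) \textbf{194} (2021), 509--517.

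\bibitem{GL2}
J. E. Greene and A. Lobb, \emph{Cyclic quadrilaterals and smooth Jordan curves}, Invent. Math. \textbf{234} (2023), 931--935.

\bibitem{GL3}
J. E. Greene and A. Lobb, \emph{Polynomial inscriptions}, arXiv:2412.09546.

\bibitem{gromov}
M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem{HZ}
H. Hofer and E. Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

\bibitem{irie}
K. Irie, \emph{Chain level loop bracket and pseudo-holomorphic disks}, J. Topol. \textbf{13} (2020), 870--938.

\bibitem{milnor}
J. Milnor, \emph{Topology from the differentiable viewpoint}, University Press of Virginia, 1965.

\bibitem{pommerenke}
Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem{ST}
A. Sukhov and A. Tumanov, \emph{Gromov's non-squeezing theorem and Beltrami type equation}, arXiv:1306.5489.

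\bibitem{TV}
D. Tonkonog and R. Vianna, \emph{Low-area Floer theory and non-displaceability}, arXiv:1511.00891.

\bibitem{wegert}
E. Wegert, \emph{Nonlinear boundary value problems for holomorphic functions and singular integral equations}, Akademie Verlag, 1992.

\end{thebibliography}
\end{document}
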